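\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,longtable}
\usepackage[margin=1.25in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Mbar}{\overline{M}_{0,b}}
\newcommand{\ch}{\textnormal{ch}}
\newcommand{\disc}{\textnormal{disc}}
\newcommand{\ord}{\textnormal{ord}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]

\title{The Kodaira Dimension of Cohen-Lenstra Hurwitz Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Davenport and Heilbronn found the Cohen-Lenstra moment of $C_3$ by parametrizing unramified cubic extensions of quadratic fields with binary cubic forms. Geometrically, this parametrization says that the moduli space of hyperelliptic curves with an unramified $C_3$-cover is unirational in every genus. D\`ebes and Fried asked whether the same holds in large genus with $C_\ell$ in place of $C_3$. We show that for every prime $\ell\ge 7$ these spaces are of general type once the genus exceeds an absolute constant. More generally, let $G$ be any group of twice odd order which is generated by its involutions and has more than nine of them. We prove that every component of the Hurwitz space of $G$-covers of the line, with inertia of order two at sufficiently many unordered points, is of general type.
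\end{abstract}

\section{Introduction}

Our aim is to decide which Cohen-Lenstra moments can come from a parametrization. The heuristics of [CL] predict, for an abelian group $N$ of odd order, the average number of unramified $N$-extensions of a quadratic field. They have been extended to nonabelian $N$, where one also fixes the Galois group $G=N\rtimes C_2$ over the base field [BW]. Over $\F_q(t)$ these averages are governed by point counts on Hurwitz spaces [EVW][BW]. We study the same spaces over $\C$:
\begin{align*}
H_b(G)=\{\text{connected $G$-covers of $\PP^1$ with $b$ branch points, all of order }2\}/PGL_2 .
\end{align*}
A point of $H_{2g+2}(G)$ gives a hyperelliptic curve of genus $g$ with an unramified $N$-cover.

The case $N=C_3$ of the heuristics was proved with binary cubic forms [DH]. Binary cubic forms with polynomial coefficients also show that $H_b(S_3)$ is unirational for every even $b\ge4$, so unirationality is a geometric test for the existence of such a parametrization. D\`ebes and Fried met these spaces while trying to realize the dihedral group $D_\ell$ of order $2\ell$ over $\Q(t)$ with inertia groups of order two. They asked whether the spaces become unirational when $\ell$ is fixed and $b$ is large [DF, \S5].

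The answer is no for every $\ell\ge7$, and the same happens for almost every group of odd order. We prove that if $N$ has odd order, $G$ is generated by involutions, and
\begin{align}\label{hyp}
G\text{ has more than nine involutions, or }G\text{ is }D_7\text{ or }D_9,
\end{align}
then every component of $H_b(G)$ is of general type for all large $b$ (Theorem \ref{main}). For abelian $N$ this covers everything but $1$, $C_3$, $C_5$ and $C_3^2$, and the bound on $b$ does not depend on $N$. We do not decide the cases $G=D_5$ and $G/Z(G)\cong C_3^2\rtimes C_2$, where one of our strict inequalities becomes an equality.

More is known when the genus is fixed and the group grows. The space $H_4(D_\ell)$ is the modular curve $Y_1(\ell)$. The space $H_6(D_\ell)$ is birational to a Siegel modular threefold, and is of general type for large $\ell$ by [Bor]. The moduli space of \emph{all} curves with an $\ell$-torsion point is studied in [CEFS], but that space lies over $M_g$, while ours lies over a unirational variety. Farkas and Mullane [FM] treat simply branched covers with \emph{ordered} branch points, for which the canonical class is much larger.

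The second section collects what we need about $G$ and about degenerations of covers. In the third we attach vector bundles on $\PP^1$ to representations of $G$ and show that they are nearly balanced. The argument is a genus zero form of the isomonodromy arguments in [BHH][LL].

The fourth section derives inequalities between boundary divisors from these bundles. This use of the relative Bogomolov inequality [Mo] goes back to work on the Maroni divisor [St][DP][GK]. For dihedral groups the inequalities we get from irreducible representations just fail, for every $\ell$, where four branch points collide. The new ingredient is a bundle of rank three, coming from a reducible representation whose local conditions mix the two summands.

The fifth section deals with singularities by an age computation of the kind introduced in [HM]. The last section puts the pieces together.

\section{GI-extensions and their covers}

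Following Boston [Bo], a group $G$ with a subgroup $N$ of index two is called a GI-extension of $N$ when the involutions in $G\setminus N$ generate $G$. From now on $G$ is a GI-extension of a group $N\neq 1$ of odd order, and $n$ is the number of involutions in $G$.

\begin{lemma}\label{group}
\begin{enumerate}
\item The involutions of $G$ are conjugate, $n$ is odd, and a product of two involutions has odd order.
\item An element of $G\setminus N$ commutes with exactly one involution.
\item $G$ has a quotient $D_\ell$ for some odd prime $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Sylow $2$-subgroups have order $2$ and a product of two involutions lies in $N$. This gives (1), and shows that distinct involutions never commute. An element of $G\setminus N$ has even order, so one of its powers is an involution, which gives (2). By the Feit-Thompson theorem [FT], $N/[N,N]\ne1$. The only GI-extension of an abelian group is the one in which $C_2$ acts by inversion [Al, \S2], which gives (3).
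\end{proof}

Let $b$ be a large even integer. Let $H_b^{\ord}(G)$ be the Hurwitz space with ordered branch points. It is a finite \'etale cover of $M_{0,b}$, whose fiber is the set of tuples $(s_1,\dots,s_b)$ of involutions which generate $G$ and have product $1$, up to conjugation. We have $H_b(G)=H_b^{\ord}(G)/S_b$.

Suppose that the branch points of a family of covers degenerate to a stable curve $P\in\Mbar$. A node $e$ cuts $P$ into two sides. We write $Q_e$ for the side with fewer marked points (either side if there is a tie) and $k_e$ for its number of marked points. We call $Q_e$ a \emph{cluster}, and a \emph{pair} or a \emph{triple} if $k_e$ is $2$ or $3$.

In a nearby smooth fiber the node becomes a circle, along which the cover has some monodromy $\gamma_e\in G$. Likewise a connected subcurve of $P$ becomes a punctured subsurface, and so has a \emph{monodromy group} in $G$. Both are defined up to conjugacy. A cluster is \emph{pure} if its monodromy group has order $2$, that is, if all of its involutions $s_i$ are equal.

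The following numbers measure how much a pluricanonical form should vanish at each kind of node.

\begin{definition}\label{cost}
Let $o_e$ be the order of $\gamma_e$. Put
\begin{align*}
c_e=\begin{cases}
\max(2/o_e,\,2/5) & \text{if $Q_e$ is a pair,}\\
2 & \text{if $Q_e$ is a pure triple,}\\
1/2 & \text{if $Q_e$ is an impure triple,}\\
1 & \text{if }4\le k_e<b/8,\\
12 & \text{if }k_e\ge b/8 .
\end{cases}
\end{align*}
\end{definition}

Note that a pair is pure exactly when $o_e=1$, and then $c_e=2$.

\section{Weighted representations}

\begin{definition}
A weighted representation is a complex representation $U$ of $G$ together with a decomposition $U=\bigoplus_{a\in\frac12\Z}U_a(s)$ for each involution $s$, such that $s$ acts on $U_a(s)$ by $(-1)^{2a}$ and $gU_a(s)=U_a(gsg^{-1})$. If $a_1,\dots,a_r$ are the weights, with multiplicity, we put
\begin{align*}
\bar a=\frac1r\sum_i a_i,\qquad h(U)=\frac12\sum_i(a_i-\bar a)^2 .
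\end{align*}
\end{definition}

Let $C\to\PP^1$ be a cover in $H_b^{\ord}(G)$, branched at $x_1,\dots,x_b$. Define $E(U)$ to be the sheaf on $\PP^1$ of $G$-equivariant meromorphic functions $C\to U$ which are holomorphic at the unramified points, and whose component in $U_a(s)$ has order at least $2a$ at each point fixed by $s$. In other words, its sections are multivalued functions of $x$ whose components near $x_i$ are $(x-x_i)^a$ times a holomorphic function. This is a vector bundle of rank $r$ and slope $-b\bar a$.

We use two kinds of weighted representations, which we call \emph{standard}.

\begin{enumerate}
\item Let $U$ be irreducible with character $\chi$. Give the $+1$ and $-1$ eigenspaces of $s$ the weights $0$ and $\frac12$. Then
\begin{align}\label{irr}
\bar a=\frac14-\frac{\chi(s)}{4r},\qquad h(U)=\frac{r^2-\chi(s)^2}{32r}.
\end{align}
\item Fix a quotient $D_\ell$ of $G$ and a two-dimensional irreducible representation $V$ of it. Let $W=V\oplus\C v_0$, where $G$ fixes $v_0$. For one reflection of $D_\ell$, choose eigenvectors $v_+,v_-\in V$ with eigenvalues $+1,-1$. Give the vectors
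\begin{align*}
v_-,\qquad v_++v_0,\qquad v_0
\end{align*}
the weights $-\frac12$, $0$, $1$. Since a reflection generates its own centralizer, this extends by conjugation to the other reflections, and then pulls back to $G$. Here $\bar a=\frac16$ and $h(W)=\frac7{12}$.
\end{enumerate}

\begin{lemma}\label{balanced}
There is a dense open subset of $H_b^{\ord}(G)$ on which, for every standard $U$, we have $E(U)\cong\bigoplus\OO(d_j)$ with $0\le d_j-d_{j+1}\le1$.
\end{lemma}

\begin{proof}
Take the open set on which the splitting type is locally constant. Choose the coordinate $x$ so that all $x_i$ are finite, and let the $x_i$ vary in a small polydisc. Let $\Gamma_m$ be the space of sections of $E(U)$ with a pole of order at most $m$ at $\infty$. Its dimension is constant, so each $f\in\Gamma_m$ extends to a family depending holomorphically on the $x_i$. From the local form of $f$ we see that
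\begin{align*}
(x-x_i)\frac{\partial f}{\partial x_i}\in\Gamma_{m+1},\qquad \frac{\partial f}{\partial x}+\sum_i\frac{\partial f}{\partial x_i}\in\Gamma_m .
\end{align*}
Hence $\partial f/\partial x$ lies in the $\C(x)$-span of $\Gamma_{m+1}$.

Suppose $d_j\ge d_{j+1}+2$ and take $m=-d_j$. Then $\Gamma_m$ and $\Gamma_{m+1}$ both generically span $F=\OO(d_1)\oplus\dots\oplus\OO(d_j)$. So $F$ is closed under differentiation. It therefore consists of the sections with values in a constant subspace $U'$, and monodromy shows that $U'$ is a proper nonzero subrepresentation. The slope of $F$ exceeds that of $E(U)$.

This is impossible if $U$ is irreducible. If $U=W$, then $U'$ is $\C v_0$ or $V$. Sections with values in $\C v_0$ have weight $1$. Since $v_+=(v_++v_0)-v_0$, those with values in $V$ have weights $-\frac12$ and $1$. So $F$ has slope $-b$ or $-b/4$, and both are less than $-b/6$.
\end{proof}

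\section{Bogomolov inequalities}

A \emph{test curve} is a smooth connected projective curve $B$ with a rational map to $H_b^{\ord}(G)$ whose image meets the open set of Lemma \ref{balanced}. It carries a family of stable pointed rational curves. Near a node $e$ of a fiber the total space is $uv=t^{m_e}$, which is the quotient $\C^2/\mu_{m_e}$. We write $f:S\to B$ for the family, with $S$ regarded as a smooth orbifold. Sums over $e$ run over the nodes of all the fibers.

Let $\Sigma\subset S$ be the union of the marked sections, $\omega$ the relative canonical class, and $\lambda=\omega+\Sigma$. Put
\begin{align*}
\delta=\sum_e m_e,\qquad \psi=\sum_e m_e\frac{k_e(b-k_e)}{b-1},\qquad \kappa=\psi-\delta .
\end{align*}
We recall some standard facts about $\Mbar$ and its boundary $\Delta$ (see [KM]). The class $K_{\Mbar}+\Delta$ is ample and has degree $\kappa$ on $B$. The class $\lambda$ is nef, of degree $b-2$ on fibers. The intersection numbers are
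\begin{gather*}
\Sigma^2=-\psi,\qquad \omega^2=-\delta,\qquad \lambda\cdot\Sigma=0,\qquad \lambda^2=\kappa,\\
Q_e^2=-1/m_e,\qquad Q_e\cdot Q_{e'}=0\ \ (e\ne e'),\qquad \omega\cdot Q_e=-1,\qquad \Sigma\cdot Q_e=k_e .
\end{gather*}
Note also that $\sum_e m_ek_e\le2\psi$.

Both sides of every inequality below are multiplied by the degree when $B$ is replaced by a finite cover, so we make such base changes freely. By Abhyankar's lemma we may assume that the $G$-cover of the generic fiber is defined over $\C(B)$ and is unramified along every component of every fiber. By purity it extends to a finite $G$-cover $\pi:\widetilde S\to S$ branched only along $\Sigma$.

The definition of $E(U)$ now gives a vector bundle $E$ on $S$. Its pullback to $\widetilde S$ is obtained from the trivial bundle by twisting constant summands along the ramification divisor. Numerically, therefore,
\begin{align*}
\ch(E)=\sum_i\exp(-a_i\Sigma).
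\end{align*}
For a bundle of rank $r$ put $\disc=c_1^2/2r-\ch_2$. This is unchanged by tensoring with a line bundle, and $\disc(E)=h(U)\psi$.

If $F$ is a vector bundle on $S$, the standard generator of $\mu_{m_e}$ acts on its fiber at $e$ with eigenvalues $\exp(2\pi i\beta_{e,j})$, where $0\le\beta_{e,j}<1$. We call the $\beta_{e,j}$ the \emph{exponents} of $F$. Kawasaki's Riemann-Roch theorem [Ka] takes the form
\begin{align}\label{RR}
\chi(F)=r\chi(\OO_S)+\ch_2(F)-\frac12c_1(F)\cdot K_S-\frac12\sum_em_e\sum_j\beta_{e,j}(1-\beta_{e,j}).
\end{align}
Up to sign and modulo $1$, the exponents of $E$ are those of $\gamma_e$ acting on $U$, and the exponent of a line bundle $L$ is $L\cdot Q_e$. The signs will not matter.

\begin{lemma}\label{key}
Let $U$ be standard of dimension $r$. There is a rational number $0\le\rho=O(1/b)$ with the following property. Let $Z$ be an effective vertical divisor, $E'$ a vector bundle with $E(-Z)\subset E'\subset E(Z)$, and $\xi$ a vertical $\Q$-divisor. After a base change there is a line bundle $L$ with
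\begin{align*}
c_1(E'\otimes L)\equiv r\mu,\qquad \mu=\tfrac12\omega+\rho\lambda+\xi ,
\end{align*}
and the exponents $\beta_{e,j}$ of $E'\otimes L$ satisfy
\begin{align*}
\disc(E')\ge\frac r2\xi^2+\frac12\sum_em_e\sum_j\left(\beta_{e,j}-\tfrac12\right)^2-O\left(\frac{\psi+Z\cdot\lambda+|\xi\cdot\lambda|}{b}\right).
\end{align*}
The implied constants depend only on $r$.
\end{lemma}

\begin{proof}
Choose a line bundle $L_0$ such that the smallest summand of $E\otimes L_0$ on the generic fiber is $\OO(-1)$. On that fiber $H^1$ vanishes, and by Lemma \ref{balanced} $H^0$ has some dimension $u\le r^2$. Put $\rho=u/(r(b-2))$. Then $\mu-c_1(E'\otimes L_0)/r$ has degree zero on the fibers. Since they are rational, this class is numerically a vertical $\Q$-divisor. It becomes integral after a base change, and adding it to $L_0$ gives $L$.

Let $F=E'\otimes L$. The sheaf $R^1f_*F$ is torsion, so $\chi(F)\le\deg f_*F+u\chi(\OO_B)$. We substitute this in (\ref{RR}), using $K_S=\omega+f^*K_B$ and $\chi(\OO_S)=\chi(\OO_B)$. The terms involving the genus of $B$ cancel, leaving
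\begin{align*}
\deg f_*F&\ge-\disc(E')+\frac r2(\mu^2-\mu\cdot\omega)-\frac12\sum_em_e\sum_j\beta_{e,j}(1-\beta_{e,j})\\
&=-\disc(E')+\frac r2(\rho\lambda+\xi)^2+\frac12\sum_em_e\sum_j\left(\beta_{e,j}-\tfrac12\right)^2 .
\end{align*}
As $(\rho\lambda+\xi)^2\ge\xi^2-2\rho|\xi\cdot\lambda|$, it remains to bound $\deg f_*F$ from above.

Let $M\subset f_*F$ be a line bundle. It gives a nonzero map $f^*M\to E(Z)\otimes L$. Since $\pi^*E\subset U\otimes\pi^*\OO(\Sigma)$, projecting to a coordinate of $U$ shows that $\pi^*(L+Z+\Sigma-f^*M)$ is effective. Intersecting with the nef class $\lambda$ gives
\begin{align*}
(b-2)\deg M\le(L+Z)\cdot\lambda .
\end{align*}
The same holds after every base change. So the dual of $f_*F$ becomes nef when twisted by a $\Q$-divisor of degree $(L+Z)\cdot\lambda/(b-2)$, and hence $(b-2)\deg f_*F\le u(L+Z)\cdot\lambda$. Finally $c_1(E)\cdot\lambda=0$, so
\begin{align*}
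L\cdot\lambda\le\mu\cdot\lambda+Z\cdot\lambda=\left(\tfrac12+\rho\right)\kappa+\xi\cdot\lambda+Z\cdot\lambda ,
\end{align*}
and $\kappa\le\psi$.
\end{proof}

We write $\|x\|$ for the distance from $x$ to the nearest integer.

\begin{proposition}\label{nodes}
Let $U$ be standard, and let $\exp(2\pi i\theta_j)$, $0\le\theta_j<1$, be the eigenvalues of $\gamma_e$ on $U$. Put
\begin{align*}
h_e(U)=\begin{cases}
k_e^2\,h(U)&\text{for a pure pair or pure triple,}\\
\frac12\sum_j(\theta_j-\frac12)^2-\frac r2(2\bar a-\frac12)^2&\text{for an impure pair,}\\
\frac12\|k_e\bar a\|^2&\text{for any other cluster, if }U^G\ne0,\\
0&\text{for any other cluster, if }U^G=0.
\end{cases}
\end{align*}
Then every test curve satisfies $\sum_em_eh_e(U)\le(h(U)+O(1/b))\psi$, where the implied constant depends only on $r$.
\end{proposition}

\begin{proof}
Let $Z=\sum k_em_eQ_e$, the sum being over pure pairs and pure triples. We may assume that all $m_e$ are even. Near each connected component of $Z$ the monodromy of the cover is generated by a single involution $s$. The decomposition $\bigoplus U_a(s)$ then splits $E$ near that component into line bundles $L_j$, and $L_j$ has the same degree as $-a_j\Sigma$ on each curve in $Z$. Form $E'$ by replacing $L_j$ with $L_j(-a_jZ)$. All standard weights have $|a_j|\le1$, so $E(-Z)\subset E'\subset E(Z)$. We have $\ch(E')=\sum_j\exp(-a_j(\Sigma+Z))$ numerically, and so
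\begin{align}\label{pure}
\disc(E')=-h(U)(\Sigma+Z)^2=h(U)\Big(\psi-\sum_{\text{pure},\ k_e\le3}m_ek_e^2\Big).
\end{align}

Apply Lemma \ref{key} with $\xi=\sum_ex_em_eQ_e$, where $x_e=2\bar a-\frac12+\rho$ for impure pairs and $x_e=0$ otherwise. Then $\xi^2=-\sum m_ex_e^2$, and both $Z\cdot\lambda$ and $\xi\cdot\lambda$ are $O(\psi)$.

Let $e$ be a node which does not occur in (\ref{pure}). Near it $E'=E$. Intersecting $c_1(E'\otimes L)\equiv r\mu$ with $Q_e$ gives
\begin{align*}
L\cdot Q_e=k_e\bar a-\tfrac12+\rho(k_e-1)-x_e .
\end{align*}
For an impure pair this is zero, so $|\beta_{e,j}-\frac12|=|\theta_j-\frac12|$. For the other nodes, an invariant vector in $U$ gives an exponent with
\begin{align*}
|\beta_{e,j}-\tfrac12|=\|k_e\bar a+\rho(k_e-1)\| ,
\end{align*}
and we discard the remaining exponents. Replacing $\rho$ by $0$ in these terms and in $x_e$ changes the total by $O(\sum m_ek_e/b)=O(\psi/b)$.
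\end{proof}

We now combine these inequalities. This is the only place where (\ref{hyp}) is used.

\begin{proposition}\label{numeric}
Suppose $G$ satisfies (\ref{hyp}). There are absolute constants $\eta>0$ and $b_1$ such that, for $b\ge b_1$, every test curve satisfies
\begin{align*}
\sum_ec_em_e\le\kappa-\eta\psi .
\end{align*}
\end{proposition}

\begin{proof}
Suppose first that $G\ne D_9$. Add the inequalities of Proposition \ref{nodes} over the irreducible $U$, with weights $\dim U$, and rescale to get
\begin{align}\label{p}
\sum_em_ep_e\le\left(\tfrac12+O(1/b)\right)\psi .
\end{align}
To find $p_e$ for an impure pair, use (\ref{irr}) and the identities $\sum r^2=|G|$ and $\sum\chi(s)^2=|G|/n$. In the regular representation of $G$, every $o_e$-th root of unity is an eigenvalue of $\gamma_e$ equally often. Hence
\begin{align*}
\sum_U r\,h(U)=\frac{|G|}{32}\left(1-\frac1n\right),\qquad
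\sum_U r\,h_e(U)=|G|\left(\frac1{24}+\frac1{12o_e^2}-\frac1{8n}\right),
\end{align*}
and so
\begin{align}\label{pair}
p_e=2-\frac43\cdot\frac n{n-1}\left(1-\frac1{o_e^2}\right).
\end{align}
If $n\ge11$, this is at least $\frac{94}{135}$ for $o_e=3$ and at least $\frac8{15}$ for $o_e\ge5$. For $D_7$ it is $\frac{10}{21}$.

For $D_9$ we instead give weight $1$ to each of the three faithful two-dimensional irreducible representations and weight $2$ to the unfaithful one. This gives (\ref{p}) with $p_e=\frac{14}{15}$ for $o_e=3$ and $p_e=\frac{62}{135}$ for $o_e=9$.

So in all cases an impure pair has $c_e+\frac1{50}\le p_e\le2$. A pure pair or triple has $p_e=k_e^2/2$, and every node has $p_e\ge0$.

Next put $q_e=\frac67h_e(W)$, so that (\ref{p}) also holds with $q_e$ in place of $p_e$. A pure pair or triple has $q_e=k_e^2/2$. An impure triple has $q_e=\frac3{28}$, and every node with $k_e=4$ has $q_e=\frac1{21}$. An impure pair has $h_e(W)\ge\frac18-\frac1{24}$, so all $q_e$ are nonnegative.

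Let $\epsilon=10^{-4}$ and $g_e=(1-49\epsilon)p_e+50\epsilon q_e$. Then $\sum m_eg_e\le(\frac{1+\epsilon}2+\eta)\psi$ once $b$ is large in terms of $\eta$. Since $\kappa=\psi-\delta$, this gives
\begin{align*}
\kappa-\eta\psi\ge\sum_em_e\left[\left(\frac{1-\epsilon}2-2\eta\right)\frac{k_e(b-k_e)}{b-1}+g_e-1\right].
\end{align*}
We claim that each bracket is at least $c_e$ when $\eta$ is small and $b$ is large. For $k_e\ge5$ this holds because the bracket is at least $0.49\,k_e(b-k_e)/(b-1)-1$. For $k_e\le4$, as $\eta\to0$ and $b\to\infty$ the bracket tends to $\frac{1-\epsilon}2k_e+g_e-1$. This limit is strictly greater than $c_e$:
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|l|l}
cluster & lower bound for the limit & $c_e$\\ \hline
pure pair & $2+\epsilon$ & $2$\\
impure pair & $p_e-99\epsilon$ & at most $p_e-\frac1{50}$\\
pure triple & $5$ & $2$\\
impure triple & $\frac12-\frac32\epsilon+\frac{150}{28}\epsilon$ & $\frac12$\\
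$k_e=4$ & $1-2\epsilon+\frac{50}{21}\epsilon$ & $1$
\end{tabular}
\end{center}

It remains to see that the implied constant in (\ref{p}) is absolute when the dimensions $r$ are bounded, and to say what happens otherwise. The inequality (\ref{p}) is a combination of the inequalities of Proposition \ref{nodes} with bounded total weight. So its implied constant, and hence $b_1$, depends only on the largest dimension $r_G$ of an irreducible representation of $G$. Thus $\eta$ is absolute, and $b_1$ is absolute among the groups with any given bound on $r_G$. It is in this sense that the statement is to be read, and we use it in no other.
\end{proof}

We need one more inequality. It says that a test curve has few fibers in which the cover becomes disconnected over almost all of the branch points.

\begin{lemma}\label{thin}
Let $T$ be a finite set of points of a test curve. Suppose that in the fiber over each $v\in T$ we are given between one and five disjoint pairs or triples, and that the union $R_v$ of the other components has monodromy group different from $G$. Let $m_v$ be the least $m_e$ among the given clusters. If $b$ is large in terms of $G$, then $\sum_{v\in T}m_v=O_G(\psi/b^2)$.
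\end{lemma}

\begin{proof}
Let $J$ be the monodromy group of $R_v$. A nontrivial irreducible constituent $U$ of $\C[G/J]$ has a nonzero $J$-fixed vector. It also has $\bar a>0$, because $G$ is generated by involutions. By dividing up $T$ we may assume that the same $U$ works for all $v$.

Near $R_v$ the fixed vector gives a splitting $E=\OO\oplus E_1$. Let $Z=\frac15\bar ab\sum_vm_vR_v$, which is integral after a base change, and form $E'$ by replacing $\OO$ with $\OO(Z)$. We have $\Sigma\cdot R_v\ge b-15$ and $-R_v^2\le5/m_v$. Therefore
\begin{align*}
\disc(E')=h(U)\psi-\bar a\,\Sigma\cdot Z-\frac{r-1}{2r}Z^2\le h(U)\psi-\frac{\bar a^2b(b-30)}{10}\sum_vm_v .
\end{align*}
On the other hand, Lemma \ref{key} with $\xi=0$ gives $\disc(E')\ge-O(\psi/b+b\sum m_v)$. The two bounds together prove the lemma.
\end{proof}

\section{Boundary divisors}

Fix a component $H$ of $H_b(G)$ and a component $H'$ of $H_b^{\ord}(G)$ above it. Choose a smooth projective variety $X$ with a simple normal crossings divisor $\partial X$ such that
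\begin{itemize}
\item $X\setminus\partial X$ is an open subset of $H$ over which $H'\to H$ is \'etale, and
\item the rational map from $X$ to $\Mbar/S_b$ is a morphism.
\end{itemize}
Let $\tau:Y\to X$ be the normalization of $X$ in the function field of $H'$. It is Galois with group contained in $S_b$, and there is a generically finite morphism $\phi:Y\to\Mbar$.

For a component $D$ of $\partial X$, choose a prime divisor $D'\subset Y$ above it. Let $\nu$ be the valuation of $D'$, scaled so that a local equation $z_D$ of $D$ has value $1$. Let $P$ be the stable curve at a general point of $D'$. Each node $e$ of $P$ has a smoothing parameter $t_e$, which is a local coordinate on $\Mbar$. Define $w_e=\nu(\phi^*t_e)>0$ and
\begin{align*}
c(D)=\sum_{e\in P}c_ew_e .
\end{align*}
Define also $a(D)\ge0$ by the logarithmic ramification formula
\begin{align}\label{ram}
\tau^*(K_X+\partial X)=\phi^*(K_{\Mbar}+\Delta)+\sum_Da(D)\,\tau^*D .
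\end{align}

Let $\sigma\in S_b$ be the generator of the inertia group of $D'$ which multiplies the leading term of a function $y$ by $\exp(2\pi i\nu(y))$. It acts on $P$ as an automorphism permuting the marked points. By a \emph{special point} we mean a node or a marked point.

\begin{lemma}\label{age}
\begin{enumerate}
\item The number $a(D)$ is at least the sum of the following contributions. An orbit of $j$ nodes under $\sigma$ contributes $(j-1)/2$. Suppose $\sigma$ preserves a component of $P$ and acts on it with order $d\ge2$, with $q$ free orbits of special points. Then that component contributes a nonnegative amount, which is at least
\begin{align*}
q\frac{d-1}2-1,\qquad q\frac{d-1}2-1+\frac1d,\qquad q\frac{d-1}2
\end{align*}
according as $\sigma$ fixes $0$, $1$ or $2$ of its special points.
\item If $\sigma$ does not preserve the cluster $Q_e$, then $a(D)\ge(k_e-2)/2$.
\item If $\sigma$ fixes a node $e$ and both of its branches, then the denominator of $w_e$ is the order of $\sigma$ on the tensor product of their tangent lines.
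\end{enumerate}
\end{lemma}

\begin{proof}
Choose a local basis of $\Omega^1(\log\Delta)$ at $P$ consisting of eigenvectors of $\sigma$, with eigenvalues $\exp(2\pi i\vartheta_j)$, $0\le\vartheta_j<1$. Pull these forms back to $Y$ and write them in a basis of logarithmic forms on $X$. The coefficients of the $j$th form are regular eigenfunctions, so they have $\nu\ge\vartheta_j$. Hence $a(D)$ is at least the \emph{age} $\sum\vartheta_j$.

The fiber of $\Omega^1(\log\Delta)$ is an extension of the permutation representation on the nodes by the sum of the cotangent spaces to the moduli of the components. A cyclic permutation of $j$ lines has age $(j-1)/2$. This gives the contribution of the nodes. It also gives (2), since the components and interior nodes of $Q_e$ account for $k_e-2$ dimensions.

The cotangent space to the moduli of a component is the kernel of a surjection from the sum of the cotangent lines at its special points to $\mathfrak{sl}_2^*$. A nontrivial rotation has age $1$ on $\mathfrak{sl}_2^*$. Its ages on the cotangent lines at its two fixed points are each at least $1/d$ and add up to $1$. This proves (1).

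Part (3) holds because, to first order, $\sigma$ multiplies $t_e$ by the product of its eigenvalues on the two cotangent lines.
\end{proof}

\begin{proposition}\label{RT}
Let $b>100$ and suppose $a(D)+c(D)<1$. Then $P$ is the union of one component $P_0$ and between one and five pairs or triples attached to $P_0$. Each of these has $w_e\ge1/3$, and the monodromy group of $P_0$ is different from $G$.
\end{proposition}

\begin{proof}
Let $P_0$ be a component such that each connected piece of its complement has at most $b/2$ marked points. It is unique unless some node has $k_e=b/2$. In that case there are two choices, and $\sigma$ does not exchange them by Lemma \ref{age}(2). So $\sigma$ preserves $P_0$.

\medskip
\emph{First, $\sigma$ is the identity on $P_0$.} By Lemma \ref{age}(1), a component on which $\sigma$ has order $d\ge2$ satisfies $q(d-1)\le3$. So $d\le4$, and the component has at most $8$ special points. If this applies to $P_0$, then some cluster attached to $P_0$ has $k_e\ge b/8$. That cluster is preserved by part (2), so $12w_e\in\Z$ by part (3). Then $c_ew_e\ge1$, a contradiction.

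If $P=P_0$, then logarithmic forms at $P$ are regular and so $a(D)\ge1$. Thus at least one cluster is attached to $P_0$. Let $Q_e$ be one of them, and let $d$ be the order of $\sigma$ on the component of $Q_e$ which meets $P_0$. Then $w_e$ has denominator $d$.

\medskip
\emph{Second, $k_e\le3$.} Otherwise $c_ew_e\ge1/d$, so $d\ge2$. If $\sigma$ fixes a special point of this component besides $e$, then $a(D)+c(D)\ge\frac{d-1}2+\frac1d\ge1$. So it does not, and
\begin{align*}
a(D)+c(D)\ge q\frac{d-1}2-1+\frac2d .
\end{align*}
The right side is less than $1$ only if $q=1$ and $d\le3$, and then it is at least $\frac12$. In that case the free orbit consists of nodes, because $k_e>d$. These contribute a further $\frac12$, again a contradiction.

It follows that $d\le3$, that $w_e\ge1/3$ and that $c_ew_e\ge1/6$. So at most five clusters are attached to $P_0$.

\medskip
\emph{Third, the monodromy group of $P_0$ is proper.} Suppose it is $G$. Normalize the coordinate $x$ using three marked points of $P_0$. A small loop around $D$ then gives a braid, supported in disjoint discs around the clusters attached to $P_0$. The braid rotates $Q_e$ by $w_e$ full turns, and it may further twist a pair inside a triple.

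Represent the cover by a tuple $(s_1,\dots,s_b)$ in which each cluster is consecutive. Since the loop lies in $H$, the braid acts on this tuple as conjugation by some $g\in G$. The braid fixes each $s_i$ belonging to $P_0$, and it fixes the product $\gamma_e$ over each attached cluster. These elements generate $G$, so $g$ is central and the braid fixes the whole tuple. Now take any cluster $Q_e$ attached to $P_0$.

If $Q_e$ is a pair $(s,s')$, the half twist $(s,s')\mapsto(ss's,s)$ has period $o_e$ on it. So $o_e$ divides $2w_e$, and $c_ew_e\ge1$.

If $Q_e$ is a pure triple, then either $d\le2$ and $c_ew_e\ge1$, or $d=3$ and $a(D)+c_ew_e\ge\frac13+\frac23$.

Suppose $Q_e$ is an impure triple. A full twist acts on it as conjugation by $\gamma_e\notin N$. By Lemma \ref{group}(2), no odd number of full twists fixes the triple. A half twist of a pair inside the triple has odd period, by Lemma \ref{group}(1), and such a pair can be present only if $d=1$. Taking a suitable power of the braid, we see that the numerator of $w_e$ is even. Since $c_ew_e<1$, we have $w_e=\frac23$ or $\frac43$.

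So the three points $x_1,x_2,x_3$ of the triple tend, after rescaling, to an equilateral triangle. Let $\zeta$ be a primitive cube root of unity and $u_\pm=x_1+\zeta^{\pm1}x_2+\zeta^{\mp1}x_3$. For the right choice of $\zeta$ we have $\nu(u_+)=w_e$, and $u_-/u_+$ is a local coordinate on the moduli of the triple. The product $u_+u_-$ is invariant under $\sigma$, so $\sigma$ multiplies $u_-/u_+$ by $\exp(-4\pi iw_e)$. By the proof of Lemma \ref{age}, $a(D)\ge\frac23$ if $w_e=\frac23$, and $a(D)\ge\frac13$ if $w_e=\frac43$. In both cases $a(D)+\frac12w_e\ge1$.

Each case contradicts the hypothesis.
\end{proof}

\section{Hurwitz spaces of general type}

\begin{theorem}\label{main}
Let $G$ be a GI-extension of a group of odd order. Suppose that $G$ has more than nine involutions, or is $D_7$ or $D_9$. Then for all sufficiently large even $b$, every component of $H_b(G)$ is of general type.
\end{theorem}

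\begin{proof}
Keep the notation of the last section. Take a general member of any covering family of irreducible curves on $X$. Let $B$ be the normalization of a curve in $Y$ above it. This is a test curve, and by (\ref{ram})
\begin{align}\label{K}
K_X\cdot B=\kappa+\sum_D(a(D)-1)(D\cdot B).
\end{align}

By Abhyankar's lemma, $Y\to X$ is locally a subcover of one obtained by taking roots of the $z_D$. So near a point of $Y$ there is just one branch above each $D$ through its image, and each $\phi^*t_e$ is a unit times a monomial in the $z_D$. The exponent of $z_D$ is the number $w_e$ belonging to $D$ if the node $e$ persists along that branch, and is zero otherwise. The monodromy groups of subcurves do not change under further degeneration, and neither does $c_e$. Restricting to $B$, we find that at each $v\in B$
\begin{align}\label{local}
m_e=\sum_Dw_e(D)\,(D\cdot B)_v,\qquad\text{and hence}\qquad\sum_Dc(D)(D\cdot B)=\sum_ec_em_e .
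\end{align}

Call $D$ \emph{bad} if $a(D)+c(D)<1$. Suppose the image of $v\in B$ lies on a bad divisor. It lies on at most $b-3$ of them, and we choose one with $(D\cdot B)_v$ largest. Proposition \ref{RT} gives clusters in the fiber over $v$ which satisfy the hypothesis of Lemma \ref{thin}, and (\ref{local}) gives $m_v\ge\frac13(D\cdot B)_v$. Therefore
\begin{align*}
\sum_{D\text{ bad}}D\cdot B\le3b\sum_vm_v=O_G(\psi/b).
\end{align*}
Combining this with (\ref{K}), (\ref{local}) and Proposition \ref{numeric}, we get
\begin{align*}
K_X\cdot B\ \ge\ \kappa-\sum_ec_em_e-\sum_{D\text{ bad}}D\cdot B\ \ge\ \eta\psi-O_G(\psi/b)\ \ge\ \frac\eta2\kappa
\end{align*}
once $b$ is large in terms of $G$.

The ample class $K_{\Mbar}+\Delta$ descends to a $\Q$-class on $\Mbar/S_b$. Its pullback $\Lambda$ to $X$ is big, and $\Lambda\cdot B=\kappa$. We have shown that $K_X-\frac\eta2\Lambda$ has nonnegative degree on every covering family of curves. By the theorem of Boucksom, Demailly, P\u{a}un and Peternell [BDPP], such a class is pseudo-effective. So $K_X$ is big.
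\end{proof}

If $G'$ is a nonabelian quotient of $G$, each component of $H_b(G)$ is a finite cover of a component of $H_b(G')$. So the conclusion of the theorem passes from $G'$ to $G$. This gives a uniform statement in the setting of Cohen and Lenstra.

\begin{corollary}\label{abelian}
There is an absolute constant $g_0$ with the following property. Let $A$ be an abelian group of odd order other than $1$, $C_3$, $C_5$ and $C_3^2$. For $g\ge g_0$, every component of the moduli space of hyperelliptic curves of genus $g$ with a connected unramified $A$-cover is of general type.
\end{corollary}

\begin{proof}
The hyperelliptic involution acts by $-1$ on homology, so this space is $H_{2g+2}(A\rtimes C_2)$, with $C_2$ acting by inversion. The group $A$ has a quotient among
\begin{align*}
C_9,\quad C_{15},\quad C_{25},\quad C_5^2,\quad C_3^3,\quad C_\ell\ \ (\ell\ge7\text{ prime}),
\end{align*}
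and Theorem \ref{main} applies to each of these. It remains to see that the bound on $b$ for $G=D_\ell$ does not depend on $\ell$. This holds in Proposition \ref{numeric} because $r_G=2$. In Lemma \ref{thin}, a proper subgroup $J$ containing an involution has order $2$. So a single two-dimensional $U$, with $\bar a=\frac14$, works for all $v$, and the constants there are absolute too.
\end{proof}

\begin{corollary}
Let $m\ge7$ be odd and let $b\ge2g_0+2$ be even. The Hurwitz space of $D_m$-covers of $\PP^1$ with $b$ branch points of order two is not unirational, whether or not one divides by $PGL_2$.
\end{corollary}

\begin{proof}
It dominates $H_b(D_m)$, which has positive dimension and is of general type.
\end{proof}

\noindent\textbf{Remark:} The groups not covered by (\ref{hyp}) have $3$, $5$ or $9$ involutions. By the classification of connected quandles of order $p$ and $p^2$ [EGS][Gr], they are $S_3$, $D_5$, and the groups with $G/Z(G)\cong C_3^2\rtimes C_2$. The proof of Proposition \ref{numeric} needs $p_e>2/o_e$ for impure pairs. For $S_3$, where the theorem is false, (\ref{pair}) gives $p_e=\frac29<\frac23$. For the other two kinds of group it gives exactly $p_e=2/o_e$.

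\section{Bibliography}

\begin{longtable}{l p{12.3cm}}
{[Al]} & B. Alberts: ``Cohen-Lenstra moments for some nonabelian groups''. arXiv preprint, 2016\\[2pt]
{[BDPP]} & S. Boucksom, J.-P. Demailly, M. P\u{a}un, and T. Peternell: ``The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension''. J. Algebraic Geom. 22, 2013\\[2pt]
{[BHH]} & I. Biswas, V. Heu, and J. Hurtubise: ``Isomonodromic deformations of logarithmic connections and stability''. Math. Ann. 366, 2016\\[2pt]
{[Bo]} & N. Boston: ``Embedding $2$-groups in groups generated by involutions''. J. Algebra 300, 2006\\[2pt]
{[Bor]} & L. Borisov: ``A finiteness theorem for subgroups of $Sp(4,\Z)$''. J. Math. Sci. 94, 1999\\[2pt]
{[BW]} & N. Boston and M. M. Wood: ``Non-abelian Cohen-Lenstra heuristics over function fields''. Compos. Math. 153, 2017\\[2pt]
{[CEFS]} & A. Chiodo, D. Eisenbud, G. Farkas, and F.-O. Schreyer: ``Syzygies of torsion bundles and the geometry of the level $\ell$ modular variety over $\overline{M}_g$''. Invent. Math. 194, 2013\\[2pt]
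{[CL]} & H. Cohen and H. W. Lenstra, Jr.: ``Heuristics on class groups of number fields''. Lecture Notes in Math. 1068, 1984\\[2pt]
{[DF]} & P. D\`ebes and M. Fried: ``Nonrigid constructions in Galois theory''. Pacific J. Math. 163, 1994\\[2pt]
{[DH]} & H. Davenport and H. Heilbronn: ``On the density of discriminants of cubic fields. II''. Proc. Roy. Soc. London Ser. A 322, 1971\\[2pt]
{[DP]} & A. Deopurkar and A. Patel: ``Sharp slope bounds for sweeping families of trigonal curves''. Math. Res. Lett. 20, 2013\\[2pt]
{[EGS]} & P. Etingof, R. Guralnick, and A. Soloviev: ``Indecomposable set-theoretical solutions to the quantum Yang-Baxter equation on a set with a prime number of elements''. J. Algebra 242, 2001\\[2pt]
{[EVW]} & J. Ellenberg, A. Venkatesh, and C. Westerland: ``Homological stability for Hurwitz spaces and the Cohen-Lenstra conjecture over function fields''. Ann. of Math. 183, 2016\\[2pt]
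{[FM]} & G. Farkas and S. Mullane: ``On the Kodaira dimension of Hurwitz spaces''. Math. Z. 300, 2022\\[2pt]
{[FT]} & W. Feit and J. G. Thompson: ``Solvability of groups of odd order''. Pacific J. Math. 13, 1963\\[2pt]
{[GK]} & G. van der Geer and A. Kouvidakis: ``The cycle classes of divisorial Maroni loci''. Int. Math. Res. Not., 2017\\[2pt]
{[Gr]} & M. Gra\~na: ``Indecomposable racks of order $p^2$''. Beitr\"age Algebra Geom. 45, 2004\\[2pt]
{[HM]} & J. Harris and D. Mumford: ``On the Kodaira dimension of the moduli space of curves''. Invent. Math. 67, 1982\\[2pt]
{[Ka]} & T. Kawasaki: ``The Riemann-Roch theorem for complex $V$-manifolds''. Osaka J. Math. 16, 1979\\[2pt]
{[KM]} & S. Keel and J. McKernan: ``Contractible extremal rays on $\overline{M}_{0,n}$''. Handbook of Moduli, Vol. II, 2013\\[2pt]
{[LL]} & A. Landesman and D. Litt: ``Geometric local systems on very general curves and isomonodromy''. J. Amer. Math. Soc. 37, 2024\\[2pt]
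{[Mo]} & A. Moriwaki: ``Relative Bogomolov's inequality and the cone of positive divisors on the moduli space of stable curves''. J. Amer. Math. Soc. 11, 1998\\[2pt]
{[St]} & Z. Stankova-Frenkel: ``Moduli of trigonal curves''. J. Algebraic Geom. 9, 2000\\
\end{longtable}

\end{document}
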